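# The Blanchard–Griso shell model beyond the bending scaling, and crumpling below the exponent 5/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blanchard and Griso introduced a simplified nonlinear shell model for loads indexed by κ>1, and proved that it gives the correct minimal energy when κ=2. We prove this for every κ>2 and every C² shell, and for every 1<κ<2 for convex plates. The second result rests on a new crumpling construction: every short map of a flat sheet of thickness δ can be approximated with energy δ^β per unit thickness, for every β<2. The best previously known exponent was 5/3.

## 1. Setting and results

### The two models

We use the setting of [BG]. Let ω⊂ℝ² be a bounded Lipschitz domain and φ∈C²(ω̄;ℝ³) an injective immersion. Put t_α=∂_αφ, let n be the unit normal, and set A₀=(t₁|t₂|n). The shell 𝒬_δ is the image of Ω_δ=ω×(−δ,δ) under φ+s₃n. It is clamped over γ₀⊂∂ω, a nonempty finite union of open arcs.

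The density W is continuous on symmetric matrices, W(E)≥c|E|², and W(E)=Q(E)+o(|E|²) as E→0, where Q is a quadratic form. Put Ŵ(F)=W(½(FᵀF−I)) if det F>0, and Ŵ(F)=+∞ otherwise.

Fix f,g∈L²(ω;ℝ³) and κ>1. Let κ′=2κ−2 for κ≤2, and κ′=κ for κ≥2. Then m_{κ,δ} is the infimum, over clamped H¹ deformations, of
$$J(v)=\int_{\mathcal Q_\delta}\widehat W(\nabla v)-\int_{\mathcal Q_\delta}(\delta^{\kappa'}f+\delta^{\kappa'-2}s_3g)\cdot(v-\mathrm{id}).$$

The simplified model uses triplets V∈H¹(ω;ℝ³), R∈H¹(ω;SO(3)), v̄∈L²(ω;H¹(−δ,δ))³ with V=φ and R=I on γ₀, and
$$\int_{-\delta}^\delta\bar v\,ds_3=0,\qquad\int_{-\delta}^\delta s_3R^T\bar v\cdot t_\alpha\,ds_3=0.$$
(The factor Rᵀ is omitted in the displayed definition in [BG]. The proofs of Proposition 5.2 and Theorem 10.1 there use the condition as written here.) Set
$$Z=\operatorname{sym}\big((\partial_\alpha V-Rt_\alpha)\cdot Rt_\beta\big),\quad \Gamma(R)=\operatorname{sym}\big((\partial_\alpha R)n\cdot Rt_\beta\big),\quad S(V,R)=Z+s_3\Gamma(R).$$
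The symmetric matrix Ê has entries
$$\hat E_{\alpha\beta}=S_{\alpha\beta},\qquad 2\hat E_{\alpha3}=R^T\partial_3\bar v\cdot t_\alpha+\partial_\alpha V\cdot Rn,\qquad \hat E_{33}=R^T\partial_3\bar v\cdot n.$$
Then m^s_{κ,δ} is the minimum of
$$\begin{aligned}J^s={}&\int_{\Omega_\delta}Q(A_0^{-T}\hat EA_0^{-1})\det A_0+\delta^3\int_\omega|(\partial_1R)t_2-(\partial_2R)t_1|^2\\&+\delta\int_\omega|\partial_1V\cdot Rt_2-\partial_2V\cdot Rt_1|^2-\delta^{\kappa'+1}\mathcal L(V,R),\end{aligned}$$
where
$$\mathcal L=\int_\omega\big[2f\cdot(V-\phi)+\tfrac23g\cdot(R-I)n\big]\det A_0+\tfrac23\int_\omega g\cdot(V-\phi)\big[\det(\partial_1n|t_2|n)+\det(t_1|\partial_2n|n)\big].$$

Following [BG], the model is *justified* for κ if
$$\lim_{\delta\to0}\delta^{1-2\kappa}\,(m_{\kappa,\delta}-m^s_{\kappa,\delta})=0.\tag{1}$$

A *plate* is the case φ=ι, where ι(x)=(x,0). For a map u from a planar domain to ℝ³, its *defect* is D[u]=I−∇uᵀ∇u. A Lipschitz map is *short* if D[u]≥0 a.e.

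### Previous results

The main theorem of [BG] proves (1) for κ=2. I know of no later proof for another value of κ.

Write β=2κ−2, so that the energy per unit thickness is O(δ^β). For β>2, Γ-limits of the three-dimensional energy are known for plates [FJM2] and, when β≥4, for general shells [LMP1]. For 2<β<4 they are known under geometric hypotheses, for example for elliptic [LMP2] and developable [HLP] surfaces.

For plates with β<2, Conti and Maggi [CM] approximated short maps with energy O(δ^{5/3}), and so identified the Γ-limit for 0<β<5/3. The exponent 5/3 is the one predicted by ridge heuristics [LW]. The range 5/3≤β<2 was left open. The recent paper [Vi] obtains the exponent 5/3 in the von Kármán model and leaves its optimality open.

### New results

**Theorem A.**

(a) *For every shell as above and every κ>2, (1) holds.*

(b) *For a plate with ω convex, any γ₀ and every 1<κ<2, (1) holds. More precisely, both δ^{1−2κ}m_{κ,δ} and δ^{1−2κ}m^s_{κ,δ} converge to*
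$$-\max\{\mathcal L_0(V):V\text{ short},\ V=\iota\text{ on }\gamma_0\},\qquad \mathcal L_0(V)=\int_\omega2f\cdot(V-\iota)+\tfrac23g\cdot(\partial_1V\wedge\partial_2V-e_3).$$

Together with [BG], this justifies the model for all κ≥2 on all shells, and for the whole range κ>1 on convex plates. Curved shells and nonconvex plates with 1<κ<2 are not covered.

**Theorem B.** *Let ω be a bounded Lipschitz domain, V:ω→ℝ³ a short map, β<2 and ϵ>0. For all small δ there is u∈W^{2,∞}(ω;ℝ³) with*
$$\big\||u-V|+|D[u]|+\delta|\nabla^2u|\big\|_{L^\infty}\le\epsilon,\qquad\int_\omega|D[u]|^2+\delta^2|\nabla^2u|^2\le\delta^\beta.$$
*If ω is convex and V=ι on γ₀, one can also require u=ι near γ₀.*

**Corollary C.** *Consider an unclamped plate with Lipschitz ω, and let 0<β<2. After rescaling to Ω₁, the functionals δ^{−1−β}∫Ŵ(∇v) Γ-converge in L² to the functional that is 0 on short maps independent of s₃, and +∞ elsewhere.*

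This range is optimal, since at β=2 the limit is Kirchhoff's bending energy [FJM1]. Taking V=0 in Theorem B shows that δ^{5/3} is not the optimal cost of confining a sheet to a fixed small ball. Global injectivity is not imposed. The single-fold lower bounds in [CM, Ve] are not contradicted, because they prescribe the deformation at the ends of the fold.

## 2. Proof of Theorem B

We replace a map with small positive defect by an origami, and round its folds without stretching them. The remaining defect can be made positive again, and it is concentrated near the vertices. The construction can therefore be repeated, and each repetition improves the exponent.

Corrugations come from [N, K], and we use the small-amplitude formula of [LP]. Origami approximation and the rounding of folds are used in [CM]. Lemma 2 is a variant of the construction in [BZ], on a graded acute mesh in the spirit of [BEG]. Defects that degenerate at a boundary appear in [CS]. The main new ingredients are Lemma 3 and its iteration.

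Notation in this section is independent of the shell notation. We write p≈q if cq≤p≤Cq.

### 2.1 Scales and states

Let U⊂ℝ² be bounded and open. A *scale* is a 10⁻³-Lipschitz function ℓ:ℝ²→[0,∞) with {ℓ>0}=U. A positive function h on U is *ℓ-slow* with constant K if K⁻¹≤h(y)/h(x)≤K whenever |x−y|≤ℓ(x).

If h≤1 is ℓ-slow, then ℓh is comparable to a scale not exceeding it, with constants depending only on K. Indeed, take inf_y(ℓ(y)h(y)+10⁻³|x−y|), where ℓh=0 off U.

Let η>0 be a small absolute constant, fixed in Lemma 2. A *state* (u,a,ℓ) consists of a smooth map u:U→ℝ³, a positive function a and a scale ℓ, such that
$$|D[u]-a^2I|\le\eta a^2,\qquad|\nabla^2u|\le\eta a/\ell,\qquad|a(y)-a(x)|\le\eta a(x)\ \text{ for }|x-y|\le\ell(x).$$

**Lemma 1.** *There is an absolute integer N such that for each K≥1 there is c₀>0 with the following property. Let λ be a scale, and let a≤b be λ-slow with constant K, with b²≤c₀a. Let u be smooth, with*
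$$a^2I\le D[u]\le b^2I,\qquad|\nabla D[u]|\le Kb^2/\lambda,\qquad|\nabla^{j+1}u|\le Kb\lambda^{-j}\quad(1\le j\le N).$$
*Then there is a state (u′,a′,ℓ′) with*
$$a'\approx a,\quad \ell'\approx\lambda(a/b)^N,\quad|u'-u|\le Cb\lambda,\quad|\nabla u'-\nabla u|\le Cb.$$
*The constants depend only on K.*

*Proof.* Let q=b/a. For a large constant T, put ν_p=(Tq²)^{p+1}/λ, and choose a scale μ≈1/ν₀ with μ≤λ. Until T is fixed, constants do not depend on it.

A Whitney covering gives balls B_i=B(x_i,μ(x_i)) and functions χ_i∈C_c^∞(B_i) with Σχ_i²=1 and |∇^jχ_i|≤C_jν₀^j. The balls split into N₀ families of disjoint balls, where N₀ is absolute. Set N=4N₀+3 and a′²=Σχ_i²a(x_i)². Diagonalize
$$D[u](x_i)-a(x_i)^2I=\sum_{k=1}^2c_{ik}^2\,\xi_{ik}\otimes\xi_{ik},\qquad|\xi_{ik}|=1.$$
The bound on ∇D[u] gives
$$D[u]=a'^2I+\sum_{i,k}(c_{ik}\chi_i)^2\xi_{ik}\otimes\xi_{ik}+O(a^2/T).$$

We perform steps p=1,…,2N₀, one for each family and each k. Let u denote the current map and n_u its unit normal. On each ball of the family, add
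$$\frac{\sqrt2A}{\nu}\sin(\nu\xi\cdot x)\,n_u-\frac{A^2}{4\nu}\sin(2\nu\xi\cdot x)\,\partial_\xi u,\qquad A=c_{ik}\chi_i,\quad\xi=\xi_{ik},\quad\nu=\nu_p(x_i).$$
By induction, after step p we have |D[u]|≤Cb² and |∇^{j+1}u|≤Cbν_p^j for 1≤j≤N−p. The gradient of the increment is
$$\sqrt2A\cos(\nu\xi\cdot x)\,n_u\otimes\xi-\tfrac12A^2\cos(2\nu\xi\cdot x)\,\partial_\xi u\otimes\xi,$$
plus a normal term O(b/(Tq²)) and a term O(b²/(Tq²)). Hence the metric increases by A²ξ⊗ξ+O(a²/T+b⁴).

Choose T large and then c₀ small. The final map satisfies |D[u′]−a′²I|≤ηa′² and |∇²u′|≤Caq^N/λ. Also |∇a′|≤Caν₀. A scale ℓ′ comparable to a small multiple of λq^{−N} completes the state. ∎

### 2.2 An origami with uniformly nondegenerate folds

**Lemma 2.** *If η is small enough, the following holds for every state with a≤η. There are a locally finite triangulation of U and a continuous map u₀ that is affine and isometric on each face F, with gradient G_F. The faces have diameter ≈ℓ and angles ≥c. Moreover*
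$$|u_0-u|\le Ca\ell,\qquad|\nabla u_0-\nabla u|\le Ca,\qquad|G_F-G_{F'}|\approx a\ \text{ if }F,F'\text{ share an edge}.$$
*All constants are absolute.*

*Proof.* **An acute mesh.** Take nested tilings of ℝ² by equilateral triangles of side 2^{−j}, j∈ℤ. Group the level-j triangles into regular hexagons of six triangles. Let X_j be the union of the closed hexagons that meet {ℓ≤2^{−j}}.

Then ℓ≤1.002·2^{−j} on X_j, and ℓ>2^{−j} off its interior. So X_{j+1}⊂X_j and dist(X_{j+1},∂X_j)≥400·2^{−j}. Tile the closure of X_{j−1}∖X_j by level-j triangles. Together these tiles cover U.

The hanging nodes are the midpoints of the level-j edges in ∂X_j. A triangle has only one side on the boundary of its hexagon, so it has at most one hanging node. Join that node to the opposite vertex, then move it perpendicularly into X_j by 2^{−j}/100. The two right triangles become acute. The adjacent smaller triangles were equilateral and remain acute. We obtain a triangulation with diameters ≈ℓ and angles in [c,π/2−c].

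**The map.** Near a given triangle we regard a and ℓ as constants; for a, the relative error is O(η). Put u₀=u at the mesh vertices. For an edge AB, the state inequalities give
$$|u(A)-u(B)|^2=|A-B|^2\big(1-a^2+O(\eta a^2)\big).$$

Let a mesh triangle have circumcentre O and circumradius R. The circumradius is a smooth homogeneous function of the sides, so the image triangle has squared circumradius R²(1−a²+O(ηa²)). Define u₀(O) as the point on its positive side at distance R from its three vertices. Its height is aR(1+O(η)). The unit normals of adjacent image triangles differ by O(ηa).

The kites AOBO′, where O and O′ are the circumcentres on the two sides of an edge AB, tile U. Let R,R′ be the corresponding radii and E the midpoint of AB. Put b=|AE|, d=|OE| and d′=|O′E|; all are ≈ℓ. Define h>0 by h²=b²−|u(A)−u(B)|²/4. Then h=ab(1+O(η)).

The points u₀(O) and u₀(O′) lie in the plane bisecting u(A)u(B). Identify this plane with ℂ, with origin at the midpoint and imaginary axis along the normal of the first image triangle. Orient the real axis so that u₀(O) has negative real part. The two points have moduli exactly (d²+h²)^{1/2} and (d′²+h²)^{1/2}. Their imaginary parts are aR(1+O(η)) and aR′(1+O(η)).

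Hence there are unit-speed lines p_±(t)=e^{iϑ_±}(t±ih) with p₊(−d)=u₀(O) and p₋(d′)=u₀(O′), where
$$\vartheta_+=-a\frac{R-b}{d}+O(\eta a),\qquad\vartheta_-=a\frac{R'+b}{d'}+O(\eta a).$$
They satisfy p₊(t₀)=p₋(t₀) for
$$t_0=h\cot\frac{\vartheta_--\vartheta_+}2=\frac{2b\,(1+O(\eta))}{(R-b)/d+(R'+b)/d'}.$$
Since R−b and R′−b are at least cℓ, we have cℓ≤t₀≤d′−cℓ.

Let P∈EO′ satisfy |EP|=t₀, and set u₀(P)=p_±(t₀). The distance from p_±(t) to each of u(A), u(B) is (t²+b²)^{1/2}. So affine interpolation is isometric on AOP, BOP, AO′P and BO′P. These are the faces, and they are uniformly nondegenerate. At their vertices u₀−u=O(aℓ), which gives all the upper bounds.

**Lower bound on the folds.** Consider the component of u₀/a along a fixed nearby normal. Up to O(η), it has slope 1 along AO and AO′. In the direction AE its slope is +1 on AOP and −1 on AO′P. The same holds with B in place of A. Thus, up to O(η):

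- Across OP and O′P, the slope along AB jumps by 2.
- Across AP and BP, the slope along OO′ jumps by (ϑ₋−ϑ₊)/a≥c.
- Consider an edge AO. On each adjacent face, the slope perpendicular to AO and into the face is tan(θ/2) or −cot(θ/2). Here θ∈[c,π/2−c] is the angle OAE in the kite containing that face. The jump is the sum of two such numbers. It is bounded away from zero, since tan(θ/2)∈[c,1−c] and cot(θ/2)≥1.

Taking η small finishes the proof. ∎

### 2.3 Concentrating the defect

**Lemma 3.** *For each m≥1 there are a₀,ρ₀∈(0,η] and C with the following property. Let (u,a,ℓ) be a state with a≤a₀, and let 𝒵 be the vertex set of the triangulation in Lemma 2. Let ρ:U→(0,ρ₀] be ℓ-slow with constant 2, and put*
$$r=1+\frac{\operatorname{dist}(\cdot,\mathcal Z)}{\rho\ell}.$$
*Then there is a state (u′,a′,ℓ′) with*
$$a'\le Car^{-m},\qquad\frac{a'}{\ell'}\le C\frac a{\rho\ell}\,r^N,\qquad|u'-u|\le Ca\ell,\qquad|\nabla u'-\nabla u|\le Ca.\tag{2}$$

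*Proof.* We choose t small, then M large, and finally ρ₀ and a₀ small. In Steps 1–3, the constants c and C do not depend on t or M.

For z∈𝒵, let L_z=ρ(z)ℓ(z) and w_z=L_z/M. Let h_z be the piecewise affine hat function of z. The lengths belonging to neighbouring vertices are comparable, and we write L and w in estimates. Note that r≤C/ρ. On {h_z≥1/40},
$$r\approx1+|x-z|/L_z\approx1+(1-h_z)/\rho(z).$$
We shall use the following identity, valid for convex weights π_i and matrices with G_iᵀG_i=I:
$$I-\Big(\sum\pi_iG_i\Big)^T\Big(\sum\pi_iG_i\Big)=\tfrac12\sum_{i,j}\pi_i\pi_j(G_i-G_j)^T(G_i-G_j).\tag{3}$$

**Step 1: two ways to round the folds.** Let e=zz′ be an edge with unit normal ν_e. Use coordinates y along e and s across it. After a rigid motion of ℝ³, near e we have
$$u_0=(y,\ s\cos\alpha,\ |s|\sin\alpha),\qquad\alpha\approx a.$$

There is a smooth odd function k, equal to sgn outside (−1,1), with ∫_{−1}^1 cos(αk)=2cos α and with all derivatives bounded independently of α. To find it, fix two smooth odd functions equal to sgn outside (−1,1), one with |k₀|≤1 and one with ∫_{−1}^1 k₁²>2. For small α, the intermediate value theorem applies on the segment joining them.

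Put w_e=min(w_z,w_{z′})/2. Replace the corner profile by the curve with tangent (cos(αk(s/w_e)), sin(αk(s/w_e))) that agrees with it for |s|≥w_e. Doing this on all edges gives a smooth **isometric** map ũ outside the discs B(z,L_z/2). The strips are disjoint there when M is large.

Next let Θ be a radial mollifier, positive exactly on the open unit disc, and put u_z=u₀∗Θ_{w_z}. Its gradient is a convex combination of the G_F. For an edge e at z, identity (3) and Lemma 2 give
$$D[u_z]\ge0,\qquad D[u_z]\ge ca^2\,\nu_e\otimes\nu_e\quad\text{where }\operatorname{dist}(x,e)\le w_z/2.\tag{4}$$
Indeed, at such points both faces adjacent to e have weight at least c. This includes points near z.

**Step 2: interpolation.** Choose smooth functions 0≤ζ_z≤1 supported in {h_z>1/40}, equal to 1 on B(z,L_z), with
$$\zeta_z\ge cr^{-m}\ \text{ on }\{h_z\ge1/20\},\qquad|\nabla^j\zeta_z|\le C_jL^{-j}r^{-m-j}\quad(j\ge0).$$
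Put θ_z=ζ_z². Within distance cℓ of z, only θ_z is nonzero. Away from these neighbourhoods, at most three are nonzero and each is O(ρ^{2m}). So Σθ_z≤1. Define
$$u_1=\Big(1-\sum\theta_z\Big)\tilde u+\sum\theta_zu_z.$$
Then ∇u₁=G+Σ(u_z−ũ)⊗∇θ_z, where G is the corresponding convex combination of gradients. By convexity, I−GᵀG≥Σθ_zD[u_z].

The term (u_z−ũ)⊗∇θ_z is supported outside B(z,L_z), in the strips |s|≤w_z around the edges at z. In such a strip, let H(s) be the weight that the mollifier gives to the face {s>0}. Then
$$D[u_z]=d_z\,\nu_e\otimes\nu_e,\qquad d_z=4H(1-H)\sin^2\alpha.$$
Also u_z−ũ=(0,O(a²w),O(aw)) and Gν_e=(0,O(1),O(a)). Hence Gᵀ(u_z−ũ)=σ_zν_e with |σ_z|≤Ca²w. We claim that
$$|\sigma_z|\le Cw\,d_z.$$
For |s|≤w_z/2 this follows from (4). For |s|≥w_z/2 we have ũ=u₀. Then u_z−ũ has only a third component, equal to 2 sin α ∫_{|s|}^{w_z}(1−H). This is at most Caw(1−H(|s|)), which proves the claim.

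For a unit vector ξ, Young's inequality now gives
$$2|\sigma_z||\nu_e\cdot\xi||\nabla\theta_z|\le\tfrac12\theta_zd_z(\nu_e\cdot\xi)^2+Ca^2w^2|\nabla\zeta_z|^2.$$
The square of (u_z−ũ)⊗∇θ_z is also at most Ca²w²|∇ζ_z|². Therefore
$$D[u_1]\ge\tfrac12\sum\theta_zD[u_z]-Ca^2M^{-2}r^{-2m-2}I.\tag{5}$$

**Step 3: spreading defect from the folds to the faces.** Fix a smooth function 0≤χ≤1 on [0,∞), equal to 1 on [0,7/8] and to 0 on [9/10,∞). Define ψ_z by
$$\psi_z''(h)=\rho(z)^{-2}\big(1+h/\rho(z)\big)^{-2m-1}\chi(h),\qquad\psi_z=0\ \text{ on }[9/10,\infty).$$
Summing over the neighbours z′ of z, put
$$\Phi_z=t\,a(z)^2w_zL_z\sum_{z'}\psi_z\big(1-h_z+\tfrac12h_{z'}\big),\qquad\Phi=\sum_z\Phi_z*\Theta_{w_z/2}.$$
The function Φ_z is continuous, supported in {h_z≥1/10}, and smooth and convex on each face. It satisfies |∇Φ_z|≤Cta²wr^{−2m}. Its distributional Hessian consists of an edge part and a face part.

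The edge part lies on the edges e at z. It has density jν_e⊗ν_e with |j|≤Cta²wr^{−2m}. After mollification it is bounded below by
$$-Cta^2r^{-2m}\sum_e\mathbf 1_{\{\operatorname{dist}(\cdot,e)\le w_z/2\}}\,\nu_e\otimes\nu_e,$$
and it is supported in {h_z≥1/20}. By (4), it is at least −¼θ_zD[u_z] if t is small. Fix such a t.

The face parts are all nonnegative. Given x, choose z for which h_z(x) is largest, so that h_z(x)≥1/3. Every argument of ψ_z is then at most 5/6 at x, and at most 7/8 on B(x,w_z). On a face zz′z″, two of the arguments are (3/2)h_{z′}+h_{z″} and h_{z′}+(3/2)h_{z″}. Their gradients are uniformly independent and have size ≈1/ℓ. So on this ball the face part of ∇²Φ_z is at least cta²M⁻¹r^{−2m−1}I.

Combining these bounds with (5),
$$D[u_1]+2\nabla^2\Phi\ge\big(ctM^{-1}-CM^{-2}\big)a^2r^{-2m-1}I.\tag{6}$$
Fix M so large that the coefficient is positive. From now on constants may depend on t and M.

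**Step 4: a change of variables.** We have
$$|D[u_1]|+L|\nabla D[u_1]|\le Ca^2r^{-2m},\qquad|\nabla^{j+1}u_1|\le C_jaL^{-j},\qquad|\nabla^{j}\Phi|\le C_ja^2L^{2-j}r^{-2m}\quad(j\ge1).\tag{7}$$
For the first estimate, apply (3) to G as a convex combination of ∇ũ and the G_F. Each nonzero term contains a factor θ_z and two factors O(a). The other terms of D[u₁] were computed in Step 2. In all these expressions, a derivative costs at most C/L. The other two estimates follow directly from the definitions.

Extend ∇Φ by zero outside U. The extension is continuous, and it is ½-Lipschitz when a₀ is small. Thus Ψ=id+∇Φ is a homeomorphism of ℝ² fixing the complement of U, and a diffeomorphism of U. It moves points by at most Ca²L. The map u₂=u₁∘Ψ⁻¹ satisfies
$$D[u_2]\circ\Psi=(\nabla\Psi)^{-1}\big(D[u_1]+2\nabla^2\Phi+(\nabla^2\Phi)^2\big)(\nabla\Psi)^{-1}.$$
By (6) and (7),
$$ca^2r^{-2m-1}I\le D[u_2]\le Ca^2r^{-2m}I,$$
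and u₂ satisfies the same bounds (7) as u₁.

Apply Lemma 1 to u₂, with lower amplitude car^{−m−1/2}, upper amplitude Car^{−m}, and a scale λ≈ρℓr^{−m}. Its smallness condition holds when a₀ is small. The resulting state satisfies (2). ∎

### 2.4 Improving the exponent

For a state and 0<γ≤2, put
$$\Lambda=\frac{a\ell}\delta,\qquad\mathcal P_\gamma=\Big(\frac{\delta a}\ell\Big)^2(1+\Lambda^\gamma)=\Big(\frac{\delta a}\ell\Big)^2+\Big(\frac{\delta a}\ell\Big)^{2-\gamma}a^{2\gamma}.$$
Then |D[u]|²+δ²|∇²u|²≤C𝒫₂.

Given γ, define γ′ by
$$\frac1{\gamma'}=\frac1\gamma+\frac1{2N+2}.$$
Apply Lemma 3 with 2mγ≥2N+3 and ρ=ρ₀(1+Λ)^{−γ′/(2N+2)}. By (2), the density of the new state satisfies
$$\mathcal P^{\rm new}_\gamma\le C\Big(\frac{\delta a}{\rho\ell}\Big)^2\big[r^{2N}+(\rho\Lambda)^\gamma r^{-3}\big].$$
On a face F we have r≤C/ρ, and the mean of r⁻³ is at most Cρ². By the choice of ρ, both ρ^{−2N−2} and (ρΛ)^γ are at most C(1+Λ)^{γ′}. Hence
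$$\int_F\mathcal P^{\rm new}_\gamma\le C\int_F\mathcal P_{\gamma'}.\tag{8}$$
Since ρ^{−N−1}≤C(1+Λ), we also have the pointwise bound
$$\delta a'/\ell'+a'^2\le C(\delta a/\ell+a^2).\tag{9}$$

Define exponents g_j by 1/g_j=1/2+j/(2N+2). Given β<2, fix k with g_k<2−β, and then m with 2mg_k≥2N+3.

Suppose we have an initial state, independent of δ, for which sup a is sufficiently small in terms of k and m. Apply the construction k times, with γ=g_{k−1},…,g₀=2 in this order. This is allowed because sup a grows by at most a fixed factor at each step. By (8), the integral of the final 𝒫₂ is controlled by that of the initial 𝒫_{g_k}. The latter density is
$$O(\delta^{2-g_k})=o(\delta^\beta)\quad\text{wherever the initial }a/\ell\text{ is bounded.}\tag{10}$$
It remains to construct the initial state.

### 2.5 The initial state and the boundary condition

**Reduction.** Let 𝒦 be the closed convex hull of γ₀ in the clamped case, and 𝒦=∅ otherwise. After an arbitrarily small uniform perturbation, we may assume that V is short near ω̄ and that V=ι near 𝒦. We verify this in each case.

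In the unclamped case, use diffeomorphisms that converge to the identity in C¹ and map ω onto a neighbourhood of ω̄ [CM, Lemma 4.1]. Compose V with their inverses and multiply by a constant slightly less than 1.

In the clamped case V is 1-Lipschitz, because ω is convex. Extend it to ℝ² by Kirszbraun's theorem. If V=ι at two points, then V=ι on the segment between them, so V=ι on 𝒦. If 𝒦 has an interior point, take it as the origin and use (1+σ)V(x/(1+σ)) with σ small.

Otherwise we may assume 𝒦=[−1,1]×{0} and ω⊂{x₂>0}. After a dilation as above, V=ι on [−1−3σ,1+3σ]×{0}. Precompose V with (1−σ)id+σπ, where π is the projection onto [−1−σ,1+σ]×{0}. Now V is (1−σ)-Lipschitz on each half-plane ±x₁>1+σ, and V(x₁,0)∈ℝe₁ for |x₁|≤1+3σ.

Take a smooth cutoff 0≤ζ≤1 equal to 1 on [−1−σ,1+σ] and supported in (−1−3σ,1+3σ). On {x₂>−h} consider
$$V\big(x_1,(x_2-h)_+\big)+\zeta(x_1)\min(x_2,h)\,e_2.$$
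This map equals ι near 𝒦. It is short for small h, by the strict shortness where ζ′≠0 and the inequality ζ′²≤C(1−ζ²). This completes the reduction.

Mollifying, we may also assume that V is smooth and short near Ō, where O is a bounded smooth neighbourhood of ω̄.

**A small defect.** In the clamped case, choose a smooth uniformly convex compact set 𝒦′⊂O containing 𝒦 in its interior, with V=ι near 𝒦′. Put
$$d=\operatorname{dist}(\cdot,\mathcal K'),\qquad U=O\setminus\mathcal K',\qquad p=N+1,\qquad\Psi_0=\mathrm{id}-t\nabla(d^{p+2}),$$
where t>0 is small. The eigenvalues of ∇²(d^{p+2}) are ≈d^p and ≈d^{p+1}. So D₀=D[ι∘Ψ₀] satisfies
$$ct\,d^{p+1}I\le D_0\le Ct\,d^pI.$$
In the unclamped case take 𝒦′=∅, U=O, d≡1 and Ψ₀=(1−t)id.

The map Ṽ=V∘Ψ₀ is close to V, equals ι∘Ψ₀ near 𝒦′, and satisfies D[Ṽ]≥D₀. We claim that Ṽ is a uniform limit of maps u, smooth on Ō∖𝒦′, such that
$$u=\iota\circ\Psi_0\ \text{ near }\mathcal K',\qquad D_0/10\le D[u]\le2D_0.\tag{11}$$

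We use the classical Nash–Kuiper stage [N, K] in the following form. Let û be a smooth immersion of a compact surface into ℝ³, χ a smooth cutoff, and P a smooth symmetric form that is positive definite on supp χ. Then an arbitrarily C⁰-small smooth perturbation, supported in supp χ, increases the induced metric by χ²P, up to an arbitrarily small uniform error.

The map ι∘Ψ₀ satisfies (11). If u satisfies (11), then û=¾u+¼Ṽ is an immersion with D[û]≥D₀/4. Apply the stage with P=D[û]−D₀/5, taking χ=0 near 𝒦′ and χ=1 outside a neighbourhood of 𝒦′ on which û=ι∘Ψ₀. The result satisfies (11). Its distance to Ṽ is at most ¾‖u−Ṽ‖_∞ plus an arbitrarily small error. Iterating proves the claim.

**Conclusion.** Apply Lemma 1 to such a u, with
$$a=c\sqrt t\,d^{(p+1)/2},\qquad b=C\sqrt t\,d^{p/2},$$
and with λ a sufficiently small multiple of dist(·,ℝ²∖U). The slowness constants depend only on p. The derivative bounds hold with K=1 once λ is small; near 𝒦′ this follows from the formula for Ψ₀. The condition b²≤c₀a holds for small t.

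We obtain a state, independent of δ, with sup a≤C√t and with map as close to V as we wish. Near 𝒦′ we have ℓ≈d^{1+N/2}, so a/ℓ is bounded there. Thus a/ℓ is bounded on U∩O′ for every O′⋐O.

Fix t small in terms of k, m and ϵ, and run the iteration of §2.4. The faces meeting a compact subset of O lie in a larger compact subset, independent of δ. So (8) and (10) give the integral bound of Theorem B on ω∩U. Estimates (2) and (9) give the uniform bounds.

Finally, u−ι and ∇u−∇ι tend to zero at ∂𝒦′, because the initial a and b do. Extension by ι on 𝒦′ therefore gives a W^{2,∞} map on ω. This proves Theorem B. ∎

## 3. Proofs of Theorem A(b) and Corollary C

From now on ε=δ^{κ−1}. We use the normalized norms ‖X‖_p=(δ⁻¹∫_{Ω_δ}|X|^p)^{1/p}, also for functions on ω. We quote two a priori estimates from [BG, (6.9), (7.7), Proposition 5.2]:
$$J(v)\le0\ \Longrightarrow\ \|\operatorname{dist}(\nabla v,SO(3))\|_2\le C\varepsilon,\tag{12}$$
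$$J^s(V,R,\bar v)\le0\ \Longrightarrow\ \delta\|\nabla R\|_2+\|\nabla V-R\nabla\phi\|_2\le C\varepsilon.\tag{13}$$
Both energies vanish at the identity, so only competitors with nonpositive energy matter.

**Compactness and loads.** Let v_δ be clamped deformations of a plate with ‖dist(∇v_δ,SO(3))‖₂→0. After rescaling to Ω₁, a subsequence converges weakly in H¹ to a map V independent of s₃, with V=ι on γ₀. The map V is short, because the matrices of operator norm at most 1 form a convex set.

We have ‖∂₃v_δ−∂₁v_δ∧∂₂v_δ‖₁→0. By the distributional continuity of minors, ∂₃v_δ converges weakly in L²(Ω₁) to ∂₁V∧∂₂V. Moreover,
$$\int_{-\delta}^\delta s_3(v_\delta-\mathrm{id})\,ds_3=\tfrac12\int_{-\delta}^\delta(\delta^2-s_3^2)(\partial_3v_\delta-e_3)\,ds_3.$$
So the work of the loads, divided by δ^{2κ−1}, tends to ℒ₀(V).

The same argument applies to pairs with ‖∇V_δ−R_δ∇ι‖₂→0, with R_δe₃ in place of ∂₃v_δ. Elastic energies are nonnegative, so (12) and (13) give the lower bounds in Theorem A(b). The maximum there is attained, by the same compactness and continuity.

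**Upper bounds.** Let V be a maximizer, and choose β′∈(2κ−2,2). Take the maps u of Theorem B with exponent β′, letting ϵ→0 slowly as δ→0. Let n_u be the unit normal of u.

The deformation v=u+s₃n_u is clamped. Its strain is bounded by C(|D[u]|+δ|∇²u|), which is uniformly small, and det∇v>0. Hence ∫Ŵ(∇v)≤Cδ^{1+β′}=o(δ^{2κ−1}).

Let R be the rotation in the polar decomposition of (∇u|n_u). Then |∇R|≤C|∇²u| and |∇u−R∇ι|≤C|D[u]|. So (u,R,0) is admissible, and its elastic and penalty terms are O(δ^{1+β′}).

In both models the rescaled work tends to ℒ₀(V). This proves Theorem A(b).

For Corollary C, bounded rescaled energy forces an L² limit to be short and independent of s₃, as above. The maps u+s₃n_u, with β′∈(β,2), are recovery sequences. ∎

## 4. Proof of Theorem A(a)

We compare the two models without identifying a limit. We smooth a competitor at many separated scales and average the results, as in the Banach–Saks argument. The average yields a competitor for both models.

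Let κ>2 and τ=ε/δ=δ^{κ−2}. Take a family of competitors for either model, with nonpositive energy. In the three-dimensional case, (12) and [BG, Theorem 3.1, (3.6), (3.7)] give, for small δ, a decomposition v=V+s₃Rn+v̄ with
$$\delta^{-1}\|\bar v\|_2+\|\nabla\bar v\|_2+\|\nabla v-R\|_2\le C\varepsilon.\tag{14}$$
In both cases R takes values in SO(3), and
$$V=\phi,\ R=I\ \text{ on }\gamma_0,\qquad\delta\|\nabla R\|_2+\|\nabla V-R\nabla\phi\|_2\le C\varepsilon.\tag{15}$$
For any deformation satisfying (14) and (15), expanding the Jacobian shows that the work of the loads is δ^{κ+1}ℒ(V,R)+o(δε²). Write S=S(V,R).

We use the scales r_j=δ|log δ|^j, for finitely many j≥1. Each satisfies r_j²=o(δ) and (r_j/δ)τ^{1/2}→0. Constants below are independent of j once δ is small.

### 4.1 Regular fields

Call a δ-dependent field *r-regular* if its components are finite sums of terms cσ or (s₃/δ)cσ. Here c∈C(ω̄) is independent of δ, and σ is a function on ω with
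$$\|\sigma\|_2+r\|\nabla\sigma\|_2+r\|\sigma\|_\infty\le C\varepsilon.\tag{16}$$

**Lemma 4.** *Let Σ be r-regular and r′/r→0. If ‖X‖₂+r′‖∂₁X‖₂+r′‖∂₂X‖₂≤Cr′ε, then δ⁻¹∫_{Ω_δ}(∂_αX)Σ=o(ε²) for α=1,2.*

*Proof.* Since ‖∂_αX‖₂≤Cε, uniform approximation reduces the claim to smooth coefficients c. Integrate by parts on each slice, and use the trace inequality ‖h‖²_{L²(∂ω)}≤C‖h‖_{L²}‖h‖_{H¹}. The result is O((r′/r)^{1/2}ε²). ∎

### 4.2 Smoothing

Write e(Y)=½(∇Yᵀ∇Y−∇φᵀ∇φ).

**Lemma 5.** *For r=r_j there is Y∈C²(ω̄;ℝ³), equal to φ near γ₀, such that:*

1. *‖V−Y‖₂+r‖∇V−∇Y‖₂≤Cr²τ;*
2. *‖∇(Y−φ)‖_∞≤Cτ^{1/2}, and δ∇(Y−φ) and δ∇²(Y−φ) are r-regular;*
3. *e(Y) satisfies (16);*
4. *X_β=(V−Y)·∂_βY satisfies ‖X‖₂+r‖∇X‖₂≤Crε.*

*Proof.* Cover ω̄ by balls B_i of radius r, centred in ω̄, with bounded overlap. Take a subordinate partition of unity χ_i with |∇^kχ_i|≤C_kr^{−k}. Choose domains ω_i with ω∩3B_i⊂ω_i⊂ω∩CB_i that are uniformly Lipschitz after rescaling. The Poincaré, Sobolev and Korn inequalities hold on them with scale-invariant constants. Put
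$$\tau_i=\|\nabla R\|_{L^2(\omega_i)}+\delta^{-1}\|\nabla V-R\nabla\phi\|_{L^2(\omega_i)},\qquad\text{so that }\sum\tau_i^2\le C\tau^2.$$

Define V_i=R_iφ+c_i as follows. If B_i meets the closure of γ₀, take R_i=I and c_i=0. In this case ∂ω_i contains an arc of γ₀ of length at least cr. Otherwise let R_i be a rotation nearest to the mean of R on ω_i, and choose c_i so that V−V_i has mean zero.

In both cases, for p<∞ and with norms on ω_i,
$$\|R-R_i\|_{L^p}\le C_pr^{2/p}\tau_i,\qquad\|V-V_i\|_{L^2}+r\|\nabla(V-V_i)\|_{L^2}\le Cr^2\tau_i.\tag{17}$$

The tangential components w^i_β=(V−V_i)·R_it_β satisfy a better estimate. We have
$$\partial_\alpha w^i_\beta=(\partial_\alpha V-Rt_\alpha)\cdot R_it_\beta+(R_i^TR-I)t_\alpha\cdot t_\beta+(V-V_i)\cdot R_i\partial_\alpha t_\beta.$$
The first and third terms are O(δτ_i) in L². The symmetric part of the middle term is O(|R−R_i|²), hence O(rτ_i²) in L².

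In the unclamped case, the skew part of R_iᵀR has mean zero. So the skew part of the middle term has mean O(rτ_i). Also w^i has mean O(r²τ_i). In the clamped case, w^i vanishes on an arc. In either case Korn's inequality gives
$$\|w^i\|_{L^2(\omega_i)}+r\|\nabla w^i\|_{L^2(\omega_i)}\le Cr\delta\tau_i.\tag{18}$$

Set Y=Σχ_kV_k. Fix i, let k range over the balls meeting B_i, and let τ̂_i be the sum of the corresponding τ_k. By (17), on B_i∩ω,
$$|R_k-R_i|+r^{-1}|V_k-V_i|\le C\hat\tau_i.\tag{19}$$
The function
$$w^{ik}_\beta=(V_k-V_i)\cdot R_it_\beta=w^i_\beta-w^k_\beta+(V-V_k)\cdot(R_k-R_i)t_\beta$$
has L² norm at most Crδτ̂_i there. Its gradient is (R_k−R_i)t_α·R_it_β+O(rτ̂_i), which is within O(rτ̂_i) of a constant. Equivalence of norms on affine functions, together with r²≤δ, gives
$$|w^{ik}|+r\,|(R_k-R_i)t_\alpha\cdot R_it_\beta|\le C\delta\hat\tau_i.\tag{20}$$

Assertion 1 follows from (17).

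For assertion 2, the Sobolev inequality gives |R_i−I|≤C_pr^{−2/p}τ. We use this with p=2 and with p large. We have ∇(Y−φ)=(R_i−I)∇φ+O(τ̂_i) on B_i, and
$$\nabla^2(Y-\phi)=\Big(\sum\chi_k(R_k-I)\Big)\nabla^2\phi+H,\qquad|H|+r|\nabla H|\le C\hat\tau_i/r.$$
The factor in parentheses is O(τ) in H¹. Summing squares over i proves assertion 2.

For assertion 3, write on B_i∩ω
$$e(Y)=\operatorname{sym}\sum_k\big[\partial_\alpha\chi_k\,w_\beta^{ik}+\chi_k(R_k-R_i)t_\alpha\cdot R_it_\beta\big]+\tfrac12\nabla(Y-V_i)^T\nabla(Y-V_i).$$
By (19) and (20), |e(Y)|+r|∇e(Y)|≤Cδτ̂_i/r, which gives (16).

Finally,
$$X_\beta=w^i_\beta-\sum_k\chi_kw^{ik}_\beta+(V-Y)\cdot\partial_\beta(Y-V_i).$$
So assertion 4 follows from (17)–(20). ∎

For Y close to φ in C¹, let P=P(Y) be the rotation in the polar decomposition of (∇Y|n_Y)A₀⁻¹. Then
$$Pn=n_Y,\qquad\partial_1Y\cdot Pt_2=\partial_2Y\cdot Pt_1,\qquad|P-R|\le C|\nabla Y-R\nabla\phi|.\tag{21}$$
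The matrix P is a smooth function of (∇φ,∇(Y−φ)), and equals I when ∇(Y−φ)=0. Let Γ_lin(Y−φ) be the linearization of Γ(P(Y)) at φ. It is linear in ∇(Y−φ) and ∇²(Y−φ), with continuous coefficients. For the maps of Lemma 5 and their convex combinations,
$$\|\Gamma(P)-\Gamma_{\rm lin}(Y-\phi)\|_2=o(\tau),\qquad\|\nabla P\|_2\le C\tau,\qquad\|P-I\|_\infty+\delta\|\nabla P\|_\infty\to0.\tag{22}$$

### 4.3 Averaging over scales

For a symmetric 2×2 matrix X, let T(X) minimize Q among symmetric 3×3 matrices T with Tt_α·t_β=X_{αβ}. The map X↦T(X) is linear, with coefficients continuous on ω̄. Let B be the bilinear form of Q, and put
$$\langle X,X'\rangle=\delta^{-1}\int_{\Omega_\delta}B\big(T(X),T(X')\big)\det A_0.$$
By minimality, B(E,T(X′))=B(T(E_tan),T(X′)) for every symmetric E, where E_tan=(Et_α·t_β).

Let Y_j be given by Lemma 5 at scale r_j. The field
$$\Sigma_j=e(Y_j)+s_3\Gamma_{\rm lin}(Y_j-\phi)$$
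is r_j-regular. We claim that
$$\langle S-\Sigma_i,\Sigma_j\rangle=o(\varepsilon^2)\qquad\text{for }i<j.\tag{23}$$
Indeed, write Y=Y_i and P=P(Y_i). Then ‖P−R‖₂≤Cr_iτ, and
$$Z-e(Y)=\operatorname{sym}\partial_\alpha X_\beta-(V-Y)\cdot\partial_{\alpha\beta}Y+O\big(|\nabla V-\nabla Y|^2+|\nabla V-R\nabla\phi|^2\big),$$
$$\delta\big(\Gamma(R)-\Gamma_{\rm lin}(Y-\phi)\big)=\operatorname{sym}\partial_\alpha\big(\delta(R-P)n\cdot t_\beta\big)+O(\delta|\nabla R||R-P|)+o_{L^2}(\varepsilon).$$
Lemma 4, with r′=r_i, handles the two derivative terms. The term (V−Y)·∂_{αβ}Y has L² norm at most Cr_i²τ(1+τ/r_i)=o(ε). The O-terms have L¹ norm at most Cr_i²τ², while ‖Σ_j‖_∞≤Cε/r_j. Their contribution is therefore o(ε²). This proves (23).

Fix an integer M. The numbers ε⁻²⟨S,Σ_j⟩, 1≤j≤M², lie in a fixed bounded interval. So M of them lie in an interval of length C/M. Let Y and Σ be the averages of the corresponding Y_j and Σ_j, and let P=P(Y).

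Expand ⟨Σ,Σ⟩. The diagonal terms contribute O(ε²/M), and (23) applies to the others. We obtain
$$\big|\langle\Sigma,\Sigma\rangle-\langle S,\Sigma\rangle\big|\le\big(C/M+o(1)\big)\varepsilon^2.\tag{24}$$
The field Σ is r₁-regular. In particular ‖Σ‖_∞→0. Also
$$\|V-Y\|_2+\|R-P\|_2\le Cr_{M^2}\tau,\qquad\text{so}\qquad\delta^\kappa|\mathcal L(V,R)-\mathcal L(Y,P)|=o(\varepsilon^2).\tag{25}$$

The difference between e(Y) and the average of the e(Y_j) is a quadratic form in the ∇(Y_i−Y_j). Its L² norm is at most Cr_{M²}τ^{3/2}=o(ε), and its gradient is O(τ^{3/2}) in L². Therefore
$$\|e(Y)\|_2\le C\varepsilon,\qquad\delta\|\nabla e(Y)\|_2=o(\varepsilon),\qquad\|e(Y)\|_\infty\to0.$$
Now Pᵀ∇Y−∇φ is a smooth function of (∇φ,e(Y)) that vanishes when e(Y)=0. With (22), this gives
$$\|\nabla Y-P\nabla\phi\|_2\le C\varepsilon,\qquad\|S(Y,P)-\Sigma\|_2+\delta\|\nabla(\nabla Y-P\nabla\phi)\|_2=o(\varepsilon).\tag{26}$$

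### 4.4 Lower bound for the original competitor

Put 𝓔=δ⟨Σ,Σ⟩−δ^{κ+1}ℒ(Y,P). We show that the original competitor has energy at least
$$\mathcal E-\big(C/M+o(1)\big)\delta\varepsilon^2.\tag{27}$$

For a triplet, the elastic energy divided by δ is at least ⟨S,S⟩≥2⟨S,Σ⟩−⟨Σ,Σ⟩. Then (24) and (25) give (27).

For a deformation, let T=T(Σ). Since ‖T‖_∞→0,
$$W(E)\ge2B(E,T)-(1+o(1))Q(T)\quad\text{for every symmetric }E.$$
To see this, fix η>0 and choose θ with W≥(1−η)Q on {|E|≤θ}. On that set, complete the square. For |E|>θ and δ small, W(E)≥cθ|E|≥2B(E,T).

The strain E=½(∇vᵀ∇v−I) satisfies
$$E_{\rm tan}=S+\operatorname{sym}(\partial_\alpha\bar v\cdot Rt_\beta)+O\big(\delta|\nabla v-R|+|\nabla v-R|^2\big).$$
By (14), the last term paired with Σ is o(ε²). In the middle term, replacing R by P changes the pairing by at most Cε·r_{M²}τ·ε/r₁=o(ε²). By (22), we may then replace P by I. Lemma 4, with r′=δ, shows that the remaining pairing is o(ε²).

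Hence δ⁻¹∫Ŵ(∇v)≥2⟨S,Σ⟩−⟨Σ,Σ⟩−o(ε²), and (27) follows as before.

### 4.5 Competitors for both models

Define y₀ and y₁ on ω by requiring that y=y₀+(s₃/δ)y₁ satisfy
$$y\cdot t_\alpha=2T(\Sigma)t_\alpha\cdot n,\qquad y\cdot n=T(\Sigma)n\cdot n.$$
These fields are r₁-regular. Put h=(δr₁)^{1/2}. Set y₀ and y₁ to zero within distance 2h of ∂ω, and mollify them at scale h.

By (16) and the bound ∫_{dist(·,∂ω)<3h}σ²≤Ch‖σ‖_{L²}‖σ‖_{H¹}, this changes them by o(ε) in L². The new fields vanish near ∂ω and satisfy
$$\delta\|\nabla y_k\|_2=o(\varepsilon),\qquad\|y_k\|_\infty+\delta\|\nabla y_k\|_\infty\to0.\tag{28}$$
Let q(s₃)=s₃²/(2δ)−δ/6.

**The deformation.** Put
$$v'=Y+s_3Pn+P(s_3y_0+qy_1).$$
It is clamped, and ∇v′−P→0 uniformly. In L²,
$$(\nabla v'-P)t_\alpha=\partial_\alpha Y-Pt_\alpha+s_3(\partial_\alpha P)n+o(\varepsilon),\qquad(\nabla v'-P)n=Py.$$
So det∇v′>0, and the strain is uniformly small. By (21) and (26), the strain equals T(Σ)+o(ε) in L². Hence J(v′)=𝓔+o(δε²).

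**The triplet.** Put
$$R'=P\exp(y_0\otimes n-n\otimes y_0),\qquad\bar v'=R'\big(s_3(y_0\cdot n)n+qy_1\big).$$
Then (Y,R′,v̄′) is admissible, since q is even and has mean zero. We have
$$R't_\beta=Pt_\beta-(y_0\cdot t_\beta)Pn+O(|y_0|^2),\qquad\partial_\alpha Y\cdot R'n=y_0\cdot t_\alpha+o_{L^2}(\varepsilon).$$
By (22) and (28), δ‖∇(R′−P)‖₂=o(ε). Thus A₀⁻ᵀÊA₀⁻¹=T(Σ)+o(ε) in L².

The second penalty is o(δε²) by (21). The first is o(δε²) by (26) and the identity
$$(\partial_1P)t_2-(\partial_2P)t_1=\partial_1(Pt_2-\partial_2Y)-\partial_2(Pt_1-\partial_1Y).$$
Hence J^s(Y,R′,v̄′)=𝓔+o(δε²).

Apply this construction and (27) to almost minimizers of each model in turn. Since δε²=δ^{2κ−1},
$$\limsup_{\delta\to0}\delta^{1-2\kappa}|m_{\kappa,\delta}-m^s_{\kappa,\delta}|\le C/M.$$
Letting M→∞ proves Theorem A(a). ∎
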